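\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\var}{Var}

\begin{document}

\title[First-passage percolation across wider cylinders]{Central limit theorem for first-passage percolation across cylinders beyond the exponent $1/(d+1)$}
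\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chatterjee and Dey showed that passage times across $[0,n]\times[-h,h]^{d-1}$ are asymptotically Gaussian when $h\le n^\alpha$ with $\alpha<1/(d+1)$, and asked whether this exponent is the true one. We prove that it is not, in any dimension $d\ge2$. The central limit theorem holds up to the exponent $\max\{(1+c)/(d+1),\,c/\sqrt d\}$, where $c>0$ is an absolute constant. It needs only two moments, holds with a polynomial rate, and uses no unproven hypothesis. For a general cross-section of bounded degree, with $k$ vertices and diameter $D$, it is enough that $\log k\cdot\log D\le c(\log n)^2$. The main step is a lower bound for the variance, obtained by a multiscale modification of the weights along the geodesic.
\end{abstract}
\maketitle

\section{Introduction}
We first describe the model and what is known about it in cylinders.

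\subsection{The model}
In the first-passage percolation model of Hammersley and Welsh~\cite{hw}, the edges of $\Z^d$ carry i.i.d.\ nonnegative weights $\omega_e$ with distribution function $F$. The weight of a path is the sum of the weights of its edges, and $a(y,z)$ is the least weight of a path from $y$ to $z$. Let $\lambda$ be the minimum of the support of $F$. Following~\cite{cd}, we call $F$ \emph{admissible} if $F(\lambda)<p_c(d)$, the threshold for bond percolation on $\Z^d$.

Three passage times are attached to a cylinder of width $h$. The time $a_n(h)$ is the least weight of a path from $0$ to $ne_1$ in $\Z\times[-h,h]^{d-1}$. The time $t_n(h)$ is defined in the same way in $[0,n]\times[-h,h]^{d-1}$. Finally, $T_n(h)$ is the least weight of a path joining the two ends of this finite cylinder.

\subsection{Limit theorems in cylinders}
Chatterjee and Dey~\cite{cd} proved Gaussian limits for all three times when $F$ is admissible, $\E\omega^p<\infty$ for some $p>2$, and $h\le n^\alpha$ with
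\begin{equation}\label{eq:cd}
\alpha<\frac1{d+1+2(d-1)/(p-2)}.
\end{equation}
They defined $\gamma_F(d)$ as the supremum of the exponents $\alpha$ for which $a_n(n^\alpha)$ has a Gaussian limit, and asked whether $\gamma_F(d)=1/(d+1)$. They obtained larger exponents under four unproven hypotheses: the existence of two scaling exponents, a curvature bound, and a monotonicity property of the variance. The question is also discussed in~\cite[Section~3.7.2]{adh}.

For a fixed cross-section, Ahlberg~\cite{ahl} developed the limit theory by regeneration. In the exactly solvable Poisson last-passage model, Dey, Joseph and Peled~\cite{djp} reached all $\alpha<2/3$. Dey and Kim~\cite{dk} recently used a block decomposition and a variance bound to prove a similar theorem on spread-out cycles. We know of no published unconditional improvement of~\eqref{eq:cd}.

\subsection{Our results}
For a nonconstant random variable $V$ with finite variance, let $\cW(V)$ be the Wasserstein-$1$ distance between $(V-\E V)/\sqrt{\var V}$ and $N(0,1)$.

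\begin{theorem}\label{thm:main}
There is an absolute constant $c_0>0$ with the following property. Let $d\ge2$, let $F$ be admissible with finite variance, and put
\[
\alpha_d=\max\Bigl\{\frac{1+c_0}{d+1},\ \frac{c_0}{\sqrt d}\Bigr\}.
\]
Then, for all large $n$ and all integers $1\le h\le n^{\alpha_d}$,
\[
\cW(a_n(h))\le Cn^{-c_0},
\]
where $C$ depends only on $d$ and $F$. The same holds for $t_n(h)$ and $T_n(h)$. In particular $\gamma_F(d)\ge\alpha_d>1/(d+1)$ for every $d\ge2$.
\end{theorem}

Thus the exponent improves in every dimension, and its order in $d$ changes from $1/d$ to $1/\sqrt d$. It also no longer depends on the number of moments, whereas the range~\eqref{eq:cd} shrinks to zero as $p\downarrow2$.

\subsection{Fluctuation exponents}
The geodesic from $0$ to $ne_1$ is expected to wander a distance $n^{\xi(d)}$ from the axis. For this point-to-point exponent, Licea, Newman and Piza~\cite{lnp} proved $\xi(d)\ge1/(d+1)$. Our proof raises this bound to $\alpha_d$, in the following sense.

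\begin{cor}\label{cor:xi}
Under the hypotheses of Theorem~\ref{thm:main}, if $1\le h_n\le n^{\alpha_d}$, then $\pr(a_n(h_n)=a(0,ne_1))\to0$.
\end{cor}

Chatterjee and Dey conjecture that $\gamma_F(d)=\xi(d)$, and $\xi(d)$ is believed to be at least $1/2$. We do not prove this conjecture. Our constant $c_0$ is extremely small, so the second term in $\alpha_d$ is the larger one only in very high dimension.

\subsection{Comparison with earlier methods}
Cutting a cylinder changes its passage time by $O(h)$, so a Gaussian limit can be expected once the variance is much larger than $h^2$. The bound $\var t_n(h)\ge cn/h^{d-1}$ of~\cite{cd}, which is in the spirit of Newman and Piza~\cite{np}, then gives the exponent $1/(d+1)$. To do better we use a dichotomy.

If the position of the geodesic can be predicted from the weights to its left much better than by a uniform guess, then a martingale estimate already improves the variance bound. If it cannot, we show that $n^{2/5-o(1)}$ weights on the geodesic can be lowered while the likelihood changes by a bounded factor. The edges to be lowered are chosen scale by scale. A weaker form of this construction needs no information about the geodesic, and it gives the exponent $c_0/\sqrt d$.

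Modifying weights near a geodesic and counting preimages is classical; see van den Berg and Kesten~\cite{vdbk}. We organize the counting with encoders and successive decoding, as in information theory~\cite{ct}. The block decomposition is that of~\cite{cd}. Their recursion for moments is replaced here by the stopping argument of Hoffmann-J\o rgensen~\cite{hj}.

\subsection{Structure of the paper}
Section~\ref{sec:gen} states the results for general cross-sections. Section~\ref{sec:glue} recalls the gluing estimates. The variance bounds are proved in Section~\ref{sec:var} and a third moment bound in Section~\ref{sec:mom}. Section~\ref{sec:clt} combines them.

\section{Generalization}\label{sec:gen}
Let $G$ be a finite connected graph with $k\ge2$ vertices, diameter $D$ and a marked vertex $o$. We call $\{j\}\times G$ the $j$-th \emph{layer} of $\Z\times G$. Let $a_n$ and $t_n$ be the passage times from $(0,o)$ to $(n,o)$ in $\Z\times G$ and in $[0,n]\times G$. Let $T_{i,j}$ be the least weight of a path from layer $i$ to layer $j$. Write $T_n=T_{0,n}$, $\sigma_n^2=\var T_n$ and $\mu=\E\omega$.

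Throughout, $\E\omega^2<\infty$ and one of the following holds:
\begin{itemize}
\item[A.] $G$ is a subgraph of $\Z^{d-1}$ and $F(\lambda)<p_c(d)$;
\item[B.] $G$ has degrees at most $\Delta$ and $F(\lambda)<1/(\Delta+1)$.
\end{itemize}
Constants $c,C$, and the meaning of ``large $n$'', depend only on $F$ and on $d$ or $\Delta$.

\begin{theorem}\label{thm:gen}
There is an absolute constant $c_1>0$ such that, if $n$ is large and
\[
\log k\cdot\log D\le c_1(\log n)^2,
\]
then $\cW(a_n)$, $\cW(t_n)$ and $\cW(T_n)$ are at most $Cn^{-1/24}$.
\end{theorem}

When $k\le D^\vartheta$, this allows $D=n^\alpha$ with $\alpha=\sqrt{c_1/\vartheta}$. The corresponding range in~\cite[Theorem~2.1]{cd} is at best $\alpha<1/(2+\vartheta)$. The cross-section may now also be superpolynomial in $n$: for bounded-degree expanders one can take $\log k$ of order $(\log n)^2/\log\log n$.

Both theorems follow from the next two propositions.

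\begin{prop}\label{prop:var}
There are absolute constants $A\ge1$ and $\kappa\in(0,1/100)$ such that the following hold.
\begin{itemize}
\item[(a)] With $L=C\exp(A\sqrt{\log k\log D})$, we have $\sigma_n^2\ge n/L$ for all $n\ge L$.
\item[(b)] In case A, if $G=[-h,h]^{d-1}$ with $1\le h\le n$ and $n$ is large, then
\[
\sigma_n^2\ge\min\{n^{3/4},\,n^{1+\kappa}/h^{d-1}\}.
\]
\end{itemize}
\end{prop}

\begin{prop}\label{prop:clt}
If every vertex of $G$ has degree at least $r\ge1$, then $\cW(a_n)$, $\cW(t_n)$ and $\cW(T_n)$ are at most
\[
C\Bigl(\frac{D+n^{1/(2r+2)}}{\sigma_n}\Bigr)^{1/3}.
\]
\end{prop}

\section{Estimates for the gluing error}\label{sec:glue}
A path realizing $T_{i,j}$ can be chosen to meet layers $i$ and $j$ only at its endpoints. Hence $T_{i,j}$ does not depend on the edges inside these two layers, and the times across consecutive blocks are independent. The following lemma is from~\cite{cd}.

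\begin{lemma}\label{lem:glue}
Let $0=n_0<\dots<n_j=n$ and $Y=T_n-\sum_{i=1}^jT_{n_{i-1},n_i}$. Then $Y\ge0$. Given all weights except those inside layers $n_1,\dots,n_{j-1}$, the variable $Y$ is stochastically dominated by a sum of $(j-1)D$ independent weights. Moreover $T_n\le a_n\le t_n$ and $\|t_n-T_n\|_2\le2D\|\omega\|_2$.
\end{lemma}

\begin{proof}
A path from layer $0$ to layer $n$ contains edge-disjoint crossings of the blocks, which gives the lower bounds. Conversely, choose an optimal crossing of each block without looking at its boundary layers. Join consecutive crossings by a path of at most $D$ edges in their common layer. For $t_n$, join the two ends of an optimal crossing to $(0,o)$ and $(n,o)$ in the same way.
\end{proof}

\section{Lower bound for the variance}\label{sec:var}

\subsection{Setting}
Fix $b>\lambda$ such that $F(b)$ still satisfies the strict inequality in A or B. Call an edge \emph{heavy} if $\omega_e>b$. For an integer $\ell\ge1$, let $\cN$ be the event that $[0,n]\times G$ contains a self-avoiding path of $\ell$ edges with no heavy edge. Then
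\begin{equation}\label{eq:light}
\pr(\cN)\le Cnk\,e^{-c\ell}.
\end{equation}
In case B this follows by counting paths. In case A we use~\cite[Proposition~5.8]{kes}: if i.i.d.\ nonnegative weights on $\Z^d$ vanish with probability less than $p_c(d)$, then the probability that some self-avoiding path from $0$ with at least $\ell$ edges has weight less than $c\ell$ is at most $Ce^{-c\ell}$. We apply it to the weights $\ind\{\omega_e>b\}$.

Put $b'=(\lambda+b)/2$, $\delta=b-b'$ and $p=F(b')\in(0,1)$. Write $\omega_e=\omega_e^{(x_e)}$, where $x_e\in\{0,1\}$ equals $0$ with probability $p$, and $\omega^{(0)}_e$, $\omega^{(1)}_e$ have the laws of $\omega$ given $\omega\le b'$ and given $\omega>b'$. All these variables are independent. We call $(\omega_e^{(0)},\omega_e^{(1)})_e$ the \emph{background}, and write $\bP,\bE$ for probability and expectation given the background. Under $\bP$ the configuration $x=(x_e)$ on $[0,n]\times G$ ranges over a finite set, and every value has positive probability. A heavy edge has $x_e=1$, and setting $x_e=0$ lowers its weight by at least $\delta$.

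A \emph{crossing to layer $j$} is a self-avoiding path from layer $0$ to layer $j$ whose other vertices lie strictly between these layers. Number the edges. Order crossings by weight, and break ties by the sum of $2^{-i}$ over the numbers $i$ of their edges. Let $\gamma$ be the least crossing to layer $n$; its weight is $T_n$. Lowering weights on $\gamma$ does not change $\gamma$.

Fix $N$ with $N\ell\le n$. For $0\le u\le N$, let $(u\ell,\gamma_u)$ be the first vertex of $\gamma$ in layer $u\ell$. Let $E_u$ be the set of edges with an endpoint strictly to the left of that layer, and put
\[
\cF_u=\sigma(x|_{E_u}),\qquad \cG_u=\sigma(x|_{E_u},\gamma_u).
\]
The initial segment of $\gamma$ up to $(u\ell,\gamma_u)$ is the least crossing that ends at this vertex. Otherwise we could substitute a smaller one and erase loops. The segment is therefore $\cG_u$-measurable, and $(\cG_u)$ is a filtration.

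For $u\ge1$, the last $\ell$ edges of this segment lie in $E_u\setminus E_{u-1}$. Let $f_u$ be the last heavy edge among them, if there is one. Outside $\cN$, all the $f_u$ exist.

Finally, put $Z_u=(x|_{E_{u-1}},\gamma_{u-1},\gamma_u)$. Let $\pi_u$ be the conditional probability, given $\cF_{u-1}$, of the realized value of $(\gamma_{u-1},\gamma_u)$. It is a positive function of $Z_u$. If $x'$ is obtained from $x$ by setting the bits of some of the edges $f_v$ to $0$, then
\begin{equation}\label{eq:mono}
\gamma(x')=\gamma(x),\qquad \pi_u(x')\ge\pi_u(x)\quad\text{for all }u.
\end{equation}
Indeed, the changed edges in $E_{u-1}$ lie on the initial segment that $Z_u$ determines. So every completion of $x|_{E_{u-1}}$ that produces the given pair $(\gamma_{u-1},\gamma_u)$ also produces it as a completion of $x'|_{E_{u-1}}$.

The following is the main estimate of the paper.

\begin{prop}\label{prop:key}
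There are absolute constants $m\ge4$ and $\beta\in(0,1/100]$ with the following property. Fix the background and $\theta\in(0,1/2]$. Let $N=m^J$ with $N\ell\le n$ and $\log((\ell+1)/p)\le J$. Let $U$ be uniform on $\{1,\dots,N\}$ and independent of $x$, and suppose that
\begin{equation}\label{eq:hyp}
\bE\pi_U^{2\theta}\le e^{\beta J}(\bE\pi_U^\theta)^2.
\end{equation}
Then, on an enlarged space, there are a configuration $x'$ and an event $\cA$ such that
\[
\bP(\cA)\ge e^{-\beta J}\Bigl(\frac{\theta}{40J}\Bigr)^2,\qquad
\bP(\cA,\,x'\in\cdot)\le e^{201/\theta}\,\bP(x\in\cdot),
\]
and $T_n(x')\le T_n(x)-\delta N^{4\theta/5}$ on $\cA\setminus\cN$.
\end{prop}

We prove it in the next three subsections, with $R=\lceil e^{10^5}\rceil$ and $m=(2R)^{100}$.

\subsection{Schemes}
Let $I\subset\{1,\dots,N\}$ be an interval. A \emph{scheme} on $I$ has a finite set of \emph{moves}. Each move $M$ carries a set of edges $e(M)$ and a \emph{size} $s(M)$. The scheme also has two kernels on moves:
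\begin{itemize}
\item an \emph{encoder} $K(\cdot\mid x)$, which is a probability and is $\cG_{\max I}$-measurable in $x$;
\item a \emph{decoder} $q(\cdot\mid x)$, which has total mass at most $1$.
\end{itemize}
Whenever $K(M\mid x)>0$, we require that there be a set of $s(M)$ indices $u\in I$ such that $e(M)$ consists of those corresponding edges $f_u(x)$ that exist. Let $x^M$ be $x$ with the bits on $e(M)$ set to $0$. The \emph{cost} of the move is
\[
\phi=\log\frac{\bP(x)\,K(M\mid x)}{\bP(x^M)\,q(M\mid x^M)}\in(-\infty,\infty].
\]
In expectations, $M$ is always drawn from $K(\cdot\mid x)$. The pair $(x^M,M)$ determines $x$, so for every $g\ge0$,
\begin{equation}\label{eq:transport}
\bE[e^{-\phi}g(x^M)]\le\bE g(x).
\end{equation}

Put $w_u=\pi_u^\theta$ and $W_I=\sum_{u\in I}w_u$. Let $\bQ_I$ be the law of $x$ with density $W_I/\bE W_I$ with respect to $\bP$. We use the same symbol for its expectation. By~\eqref{eq:mono} and~\eqref{eq:transport} with $g=W_I$,
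\begin{equation}\label{eq:pos}
\bQ_Ie^{-\phi}\le1,\qquad\text{and hence}\qquad \bQ_I\phi\ge0,\quad \bQ_I\phi^-\le1 .
\end{equation}

\subsection{Renormalization step}
Let $I$ be the union of consecutive intervals $I_1,\dots,I_m$. Suppose that each $I_i$ carries a scheme $(K_i,q_i)$ with finite costs and positive sizes. Abbreviate $\bQ=\bQ_I$, $\bQ_i=\bQ_{I_i}$, $W_i=W_{I_i}$, and put $\rho_i=mW_i/W_I$.

Draw $x$ from $\bQ$. Given $x$, independently draw moves $M_i$ from $K_i$, with costs $\phi_i$ and sizes $s_i$, and an index $\iota$ that equals $i$ with probability $\rho_i/m$. Given $\iota=i$, the law of $x$ is $\bQ_i$. Define
\[
\eta=\eta(I)=\bQ\log\rho_\iota\ge0.
\]

The next lemma says that, when $\eta$ is small, either the cost drops or the size grows.

\begin{lemma}\label{lem:step}
There is an absolute constant $\eta_0\in(0,1]$ such that the following holds. There are a scheme on $I$ with finite costs, a coupling of its move with the variables above, and an event $\cM$, such that:
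\begin{itemize}
\item[(i)] on $\cM$ we have $s\ge m^{0.44}s_\iota$ and $\phi\le201/\theta$, while off $\cM$ we have $s=s_\iota$;
\item[(ii)] $\displaystyle \bQ\phi\le\bQ\phi_\iota+\eta+4+\frac{200}\theta\,\bQ(\cM)-\bigl(0.97\cdot\ind\{\eta\le\eta_0\}-\bQ(\cM)\bigr)\log R$.
\end{itemize}
\end{lemma}

\begin{proof}
The construction is the same for every $\eta$. In the estimates, $o(1)$ denotes a quantity that tends to $0$ with $\eta$, at a rate depending only on the fixed numbers $m$ and $R$.

Pinsker's inequality gives $\bQ|\rho_i-1|\le m\sqrt{2\eta}$, and $d\bQ_i/d\bQ=\rho_i/\bQ\rho_i$. So any probability changes by only $o(1)$ if we draw $x$ from some $\bQ_i$, or if we take $\iota$ uniform and independent of everything else. Also $W_i/W_1=1+o(1)$ with probability $1-o(1)$. In particular, with $\eps=1/(2m)$, the event
\[
\cB=\{e^{-\eps}\le W_i/W_1\le e^\eps\text{ for all }i\}
\]
has probability $1-o(1)$. Call $i$ \emph{inner} if $2\le i\le m-1$. For inner $i$, put $\cH_i=\cG_{\max I_{i+1}}$ and $x^i=x^{M_i}$.

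\smallskip\noindent\textbf{Step 1. Visible moves can be located.}
For inner $i$, let $L_i$ be the density on $\cH_i$ of the law of $x^i$ with respect to the law of $x$, when $x$ is drawn from $\bQ_{i+1}$. A configuration has a \emph{flag} at $i$ if $L_i>R^2$ there. Call $M_i$ \emph{visible} if $x^i$ has a flag at $i$, and \emph{hidden} otherwise.

The configuration $x$ has a flag at $i$ with probability at most $R^{-2}+o(1)$. Therefore
\begin{equation}\label{eq:flags}
\bQ\bigl(x\text{ has more than }m/(2R)\text{ flags}\bigr)\le2/R+o(1).
\end{equation}
Let $\cD$ be the event that $\iota$ is inner, $M_\iota$ is visible, and $x$ has at most $m/(2R)$ flags. The move $M_\iota$ does not affect flags at indices up to $\iota-2$. So on $\cD$, the index $\iota$ is among the first $m/R$ flags of $x^\iota$. Define two decoders on pairs $(i,M)$:
\begin{align*}
q^{(1)}(i,M\mid x)&=\tfrac1m\,q_i(M\mid x),\\
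q^{(2)}(i,M\mid x)&=\tfrac Rm\,q_i(M\mid x)\,\ind\{i\text{ is among the first }m/R\text{ flags of }x\}.
\end{align*}

\smallskip\noindent\textbf{Step 2. Hidden moves hardly change the $w_u$.}
For each inner $i$, draw $U_i\in I_{i+1}$ with probabilities $w_u(x)/W_{i+1}(x)$, independently of the other variables given $x$. Put
\[
z_i=(U_i,Z_{U_i}(x)),\qquad z_i'=(U_i,Z_{U_i}(x^i)).
\]
Let $L_i'$ be the density of the law of $z_i'$ with respect to that of $z_i$, under $\bQ_{i+1}$. Call $i$ \emph{usable} if
\begin{equation}\label{eq:usable}
L_i'(z_i')\le R^3,\qquad w_{U_i}(x^i)\le e^\eps w_{U_i}(x),\qquad
\sum_{v\in I_{i+1},\,v\le U_i}w_v(x^i)\le e^\eps W_1(x).
\end{equation}
Since $Z_u$ determines $Z_v$ for $v\le u$, usability is a function of $(z_i,M_i)$. We claim that
\begin{equation}\label{eq:hidden}
\bQ(M_i\text{ is hidden and }i\text{ is not usable})\le2/R+o(1).
\end{equation}

We may work under $\bQ_{i+1}$. Restricted to the event that $M_i$ is hidden, the law of $x^i$ on $\cH_i$ is at most $R^2\bQ_{i+1}$. The ratio $W_{i+1}/W_1$ is $\cH_i$-measurable, and $W_1(x^i)=W_1(x)$. So on this event, apart from probability $o(1)$,
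\[
W_{i+1}(x^i)=(1+o(1))W_1(x)=(1+o(1))W_{i+1}(x).
\]
This gives the third condition in~\eqref{eq:usable}. The ratio $w_{U_i}(x^i)/w_{U_i}(x)$ is at least $1$, and its mean given $(x,M_i)$ is $W_{i+1}(x^i)/W_{i+1}(x)$. Markov's inequality gives the second condition, apart from probability $o(1)$.

For the first condition, restrict to the event that $M_i$ is hidden and $W_{i+1}(x^i)\le2W_{i+1}(x)$. There, by~\eqref{eq:mono},
\[
\frac{w_u(x)}{W_{i+1}(x)}\le\frac{2w_u(x^i)}{W_{i+1}(x^i)}\qquad(u\in I_{i+1}).
\]
So the restricted law of $z_i'$ is at most $2R^2$ times the law of $z_i$. The latter law gives mass at most $R^{-3}$ to $\{L_i'>R^3\}$. This proves~\eqref{eq:hidden}.

\smallskip\noindent\textbf{Step 3. Many usable moves can be made together.}
For each inner $i$, toss an independent coin with success probability $\tau=m^{-0.55}$. Let $Y_i=M_i$ if $i$ is usable and its coin succeeds. Otherwise let $Y_i$ be a new null move, with no edges and size $0$. The law of $Y_i$ given $(x,U_i)$ depends only on $z_i$. Call it $K_i'(\cdot\mid z_i)$.

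Put $z_i''=(U_i,Z_{U_i}(x^{Y_i}))$, and let $L_i''$ be the density of its law with respect to that of $z_i$, under $\bQ_{i+1}$. The first condition in~\eqref{eq:usable} gives $1-\tau\le L_i''\le1+\tau R^3$. Hence $|\log L_i''|\le1$, and
\begin{equation}\label{eq:chi}
\bQ_{i+1}\log L_i''(z_i'')\le\bQ_{i+1}\bigl(L_i''(z_i)-1\bigr)^2\le\tau^2R^6 .
\end{equation}

We decode $(U_i,Y_i)$ with the $\cH_i$-measurable kernel
\[
\hat q_i(u,Y\mid x)=\frac{w_u(x)}{e^\eps W_1(x)}\,
\ind\Bigl\{\sum_{v\in I_{i+1},\,v\le u}w_v(x)\le e^\eps W_1(x)\Bigr\}\,
\bQ_{i+1}\bigl(Y_i=Y\mid z_i''=(u,Z_u(x))\bigr).
\]
Its total mass is at most $1$. To compute the last factor, note that under $\bQ_{i+1}$ the probability of $z_i=z$ is proportional to $P(z)\pi(z)^{1+\theta}$. Here $P(z)$ is the $\bP$-probability of the bits recorded in $z$, and $\pi(z)$ is the value of $\pi_u$ that $z$ determines. Since $(z_i'',Y_i)$ determines $z_i$, Bayes' formula shows that at $(U_i,Y_i\mid x^{Y_i})$ the last factor equals
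\[
\frac{P(z_i)\,\pi(z_i)^{1+\theta}\,K_i'(Y_i\mid z_i)}{P(z_i'')\,\pi(z_i'')^{1+\theta}\,L_i''(z_i'')}.
\]
On $\cB$ the indicator in $\hat q_i(U_i,Y_i\mid x^{Y_i})$ equals $1$. For a null move this follows from the definition of $\cB$, and otherwise from~\eqref{eq:usable}. Also $P(z_i)/P(z_i'')=\bP(x)/\bP(x^{Y_i})$. So on $\cB$ the move $(U_i,Y_i)$ has cost
\begin{equation}\label{eq:slot}
\log\Bigl(L_i''(z_i'')\,\frac{\pi(z_i'')}{\pi(z_i)}\,\frac{e^\eps W_1(x)}{W_{i+1}(x)}\Bigr)
\le\log L_i''(z_i'')+\frac\eps\theta+2\eps
\le\log L_i''(z_i'')+\frac1{m\theta}.
\end{equation}

Now fix a parity, and regard the list of all $(U_i,Y_i)$ over inner $i$ of that parity as one \emph{compound move}. Its edge set is the union of the edge sets, and its size is the sum of the sizes. Its encoder is the product of the encoders.

Its decoder treats the indices in increasing order. At index $i$, with $v=\max I_{i+1}$, it resets to $1$ the bits of the moves already guessed, keeps the observed vertex $\gamma_v$, and applies $\hat q_i$ to the resulting pair $(x|_{E_v},\gamma_v)$. It gives up if no configuration produces that pair. If the earlier guesses are correct, this is the pair of $x^{Y_i}$, because $\gamma$ is unchanged and the later moves do not touch $E_v$. So the cost $\Phi$ of the compound move is the sum of the individual costs.

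By~\eqref{eq:slot}, $\Phi\le S$ on $\cB$, where
\[
S=\frac1\theta+\sum_i\log L_i''(z_i'')\ge-m .
\]
By~\eqref{eq:chi} and $m\tau^2R^6\le1/2$, we have $\bQ S\le1/\theta+1/2+o(1)$. By~\eqref{eq:pos}, we have $\bQ S^-\le\bQ\Phi^-+m\bQ(\cB^c)\le1+o(1)$. Hence $\bQ S^+\le2/\theta$ for small $\eta$, and then
\begin{equation}\label{eq:cheap}
\bQ(S>200/\theta)\le0.01\quad\text{for each parity}.
\end{equation}

\smallskip\noindent\textbf{Step 4. The new scheme.}
Consider the compound move with the parity of $\iota$. Let $\cM$ be the event that $\cB$ holds, that its $S$ is at most $200/\theta$, and that its size is at least $m^{0.44}s_\iota$. On $\cM$ the encoder outputs this compound move. Off $\cM$ it outputs $(\iota,M_\iota)$, with the edges and size of $M_\iota$. This encoder is $\cG_{\max I}$-measurable. The decoder is the average of $q^{(1)}$, $q^{(2)}$ and the two compound decoders.

The encoder gives $(i,M)$ probability at most $(\rho_i/m)K_i(M\mid x)$. It gives a compound move at most its probability in Step~3. Hence
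\begin{align*}
\phi&\le200/\theta+\log4&&\text{on }\cM,\\
\phi&\le\phi_\iota+\log\rho_\iota+\log4-\ind_{\cD}\log R&&\text{off }\cM.
\end{align*}
This proves (i). We have $\bQ\phi_\iota^-\le1$ by~\eqref{eq:pos}, and $\bQ(\log\rho_\iota)^-\le\bQ\rho_\iota^{-1}=1$. Therefore
\[
\bQ\phi\le\bQ\phi_\iota+\eta+4+\frac{200}\theta\bQ(\cM)-\bQ(\cD\setminus\cM)\log R .
\]
It remains to show that $\bQ(\cD\cup\cM)\ge0.97$ for small $\eta$.

Call a usable index $i$ \emph{high} if fewer than $m/R$ usable indices $j$ of the same parity have $s_j\ge s_i$. At most $2m/R$ indices are high. Suppose that $\iota$ is usable and not high. The number of such $j$ whose coins succeed is binomial, with mean at least $\tau m/R=2m^{0.44}$. By Chebyshev's inequality, the size condition in $\cM$ then fails with conditional probability at most $1/R$. Together with~\eqref{eq:flags}, \eqref{eq:hidden} and~\eqref{eq:cheap}, this gives
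\[
1-\bQ(\cD\cup\cM)\le\frac2m+\frac7R+0.02+o(1).
\]
The right side is at most $0.03$ once $\eta\le\eta_0$.
\end{proof}

\subsection{Iterating the step}
\begin{proof}[Proof of Proposition~\ref{prop:key}]
Put $\beta=\eta_0/100$. For $0\le j\le J$, divide $\{1,\dots,N\}$ into consecutive intervals of length $m^j$, which we call the intervals of level $j$.

On $\{u\}$, the encoder chooses $\{f_u\}$, or $\emptyset$ if $f_u$ does not exist. The size is $1$ in both cases. The decoder chooses uniformly among $\emptyset$ and the last $\ell$ edges of $\gamma$ before $(u\ell,\gamma_u)$. The cost is at most $\log((\ell+1)/p)\le J$. Lemma~\ref{lem:step} now defines schemes at all higher levels.

Let $\bQ^*$ be the law of $(x,U)$ with density $w_U/\bE w_U$. Let $I^j$ be the interval of level $j$ containing $U$, and let $\phi^j,s^j$ be the cost and size of a move drawn from its scheme. Given $I^j=I$, the configuration $x$ has law $\bQ_I$, and $I^{j-1}$ is distributed as $I_\iota$. So the lemma compares level $j$ with level $j-1$.

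The numbers $\eta$ telescope. With $W=\sum_{u\le N}w_u$, Jensen's inequality and~\eqref{eq:hyp} give
\[
\sum_{j=1}^J\bQ^*\eta(I^j)=\bQ^*\log\frac{Nw_U}{W}
\le\log\bQ^*\frac{w_U}{\bE w_U}+\log\bQ^*\frac{N\bE w_U}{W}\le\beta J+0 .
\]
The expected number of levels with $\eta(I^j)>\eta_0$ is therefore at most $J/100$.

Let $H$ be the sum, over the levels, of the probabilities of $\cM$. Sum (ii) over the levels and use $\bQ^*\phi^J\ge0$ and $\phi^0\le J$. This yields
\[
0\le6J+\frac{200}\theta H-(0.9603J-H)\log R .
\]
Since $\log R\ge10^5$, we get $H(1+0.002/\theta)\ge0.96J$. As $\theta\le1/2$, it follows that $H\ge1.9\,\theta J$. By (i),
\[
\bQ^*\log s^J\ge0.44H\log m\ge0.83\,\theta\log N .
\]
Put $s_*=N^{4\theta/5}>1$. Since $s^J\le N$, we obtain $\bQ^*(s^J\ge s_*)\ge0.03\,\theta$.

Let $\cA_j=\{s^j\ge s_*,\ \phi^j\le201/\theta\}$. By (i) again,
\[
\bQ^*(s^j\ge s_*)\le\bQ^*(s^{j-1}\ge s_*)+\bQ^*(\cA_j).
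\]
As $s^0=1$, some level $j$ has $\bQ^*(\cA_j)\ge\theta/(40J)$. Take $\cA=\cA_j$, and let $x'$ be the result of the move at this level.

Now return to the law $\bP$, under which $U$ is independent of $x$. The Cauchy--Schwarz inequality and~\eqref{eq:hyp} give $\bQ^*(\cA)^2\le e^{\beta J}\bP(\cA)$, which is the first assertion. The second follows from~\eqref{eq:transport}, averaged over $I^j$. On $\cA\setminus\cN$ the move lowers at least $s_*$ edges of $\gamma$ by at least $\delta$ each, which gives the third.
\end{proof}

\subsection{Completing the proof of Proposition~\ref{prop:var}}
We use Proposition~\ref{prop:key} as follows. Put $g=\delta N^{4\theta/5}$, and let $y$ be a median of $T_n(x)$ given $\cA\setminus\cN$. Then
\begin{equation}\label{eq:tails}
\min\{\bP(T_n\ge y),\ \bP(T_n\le y-g)\}\ge\tfrac12e^{-201/\theta}\,\bP(\cA\setminus\cN).
\end{equation}
If the proposition applies to every background, we may first integrate over the background, and~\eqref{eq:tails} then holds with $\pr$ in place of $\bP$. There is no measurability issue, since the construction depends on the background only through finitely many combinatorial data. We also use the following fact: a random variable that puts mass at least $\nu$ on each of two half-lines at distance $g$ has variance at least $\nu g^2/2$.

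\begin{proof}[Proof of (a)]
Take
\[
J=J_0+\bigl\lceil4\sqrt{\log k\log D/\beta}\,\bigr\rceil,\qquad
\theta=\min\Bigl\{\frac12,\frac{\beta J}{4\log k}\Bigr\},\qquad \ell=\lceil C_1J^2\rceil,
\]
and work in the cylinder of length $n_0=m^J\ell$. Here $C_1$ and then $J_0$ are large constants. We claim that
\begin{equation}\label{eq:choice}
\log k\le J^2,\qquad g\ge\delta e^{\theta J}\ge2\mu D+1 .
\end{equation}
If $D\ge\max\{2,(2\mu+1)/\delta\}$, both bounds follow from the definitions, since $k>D$ gives $\theta J\ge2\log D$. For smaller $D$, the number $k$ is bounded and it suffices to enlarge $J_0$. In particular $1/\theta\le4J/\beta$.

The pair $(\gamma_{u-1},\gamma_u)$ takes at most $k^2$ values, so $\bE\log\pi_u\ge-2\log k$. By Jensen's inequality, $(\bE\pi_U^\theta)^2\ge k^{-4\theta}\ge e^{-\beta J}$. Thus~\eqref{eq:hyp} holds for every background. By~\eqref{eq:light}, we can choose $C_1$ so that $\pr(\cN)$ is at most half of the lower bound for $\pr(\cA)$. Also $\log((\ell+1)/p)\le J$ when $J_0$ is large. So~\eqref{eq:tails} gives a number $y$ and an absolute constant $A_1$ such that
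\begin{equation}\label{eq:block}
n_0\le e^{A_1J},\qquad
\min\{\pr(T_{n_0}\ge y),\ \pr(T_{n_0}\le y-2\mu D-1)\}\ge e^{-A_1J}.
\end{equation}

Let $n\ge n_0$ and $X_i=T_{(i-1)n_0,in_0}$ for $1\le i\le n/n_0$. Apply Lemma~\ref{lem:glue} with cuts at the two ends of the $i$-th block. It shows that $\E[T_n\mid X_i]-X_i$ lies in a deterministic interval of length $2\mu D$. By~\eqref{eq:block}, $\E[T_n\mid X_i]$ has variance at least $e^{-A_1J}/2$. The $X_i$ are independent, so
\[
\sigma_n^2\ge\sum_i\var\E[T_n\mid X_i]\ge\frac n4e^{-2A_1J}.
\]
This proves (a), by the choice of $J$.
\end{proof}

\begin{proof}[Proof of (b)]
In this proof $o(1)$ refers to $n\to\infty$, uniformly in $1\le h\le n$. Take $\ell=\lceil C_1\log n\rceil$, with $C_1$ so large that $\pr(\cN)\le n^{-3d}$. Take the largest $J$ with $m^J\ell\le n$, and put $\beta'=\beta/\log m$. Then $N=n^{1-o(1)}$ and $e^{\beta J}=n^{\beta'-o(1)}$. The condition $\log((\ell+1)/p)\le J$ holds for large $n$.

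Outside $\cN$, the number of edges of $\gamma$ satisfies $|\gamma|\le\ell(T_n/b+1)$. It is always at most $(n+1)k$. Hence $\E|\gamma|\le Cn\ell$. By Markov's inequality, with probability at least $1/2$ the background satisfies
\[
\bP(\cN)\le4n^{-3d},\qquad \bE|\gamma|\le4Cn\ell .
\]
Fix such a background, and let $V$ be the variance of $T_n$ under $\bP$.

\smallskip\noindent\textbf{Case 1: \eqref{eq:hyp} holds with $\theta=1/2$.}
Then $\bP(\cA\setminus\cN)\ge n^{-\beta'-o(1)}$, and~\eqref{eq:tails} gives $V\ge n^{4/5-\beta'-o(1)}$.

\smallskip\noindent\textbf{Case 2: \eqref{eq:hyp} fails with $\theta=1/2$.}
We have $\bE\|\gamma_U-\gamma_{U-1}\|_1\le\bE|\gamma|/N\le n^{o(1)}$. So there is a fixed set of $k'\le kn^{o(1)}$ pairs that contains $(\gamma_{U-1},\gamma_U)$ with probability at least $1/2$. The probability that the pair is in this set and $\pi_U\le1/(4k')$ is at most $1/4$. Hence $(\bE\sqrt{\pi_U})^2\ge1/(64k')$, and the failure of~\eqref{eq:hyp} yields
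\begin{equation}\label{eq:predict}
\bE\pi_U\ge n^{\beta'-o(1)}/k .
\end{equation}

Let $\nabla_eT_n$ be the increase of $T_n$ when $x_e$ goes from $0$ to $1$. Then $\nabla_eT_n\ge\delta\,\ind\{f_u=e\}$. For $e\in E_u\setminus E_{u-1}$, consider the space of products of $x_e-\bE x_e$ with $\cF_{u-1}$-measurable variables. These spaces are orthogonal to each other and to the constants. Bessel's inequality gives
\[
V\ge p(1-p)\delta^2\sum_{u=1}^N\bE\sum_e\bP(f_u=e\mid\cF_{u-1})^2 .
\]
Outside $\cN$, the edge $f_u$ exists and is within distance $\ell$ of $(u\ell,\gamma_u)$. By the Cauchy--Schwarz inequality,
\[
\bE\pi_u\le\bE\sum_{y\in G}\bP(\gamma_u=y\mid\cF_{u-1})^2
\le C\ell^{2d}\,\bE\sum_e\bP(f_u=e\mid\cF_{u-1})^2+2\bP(\cN).
\]
Together with~\eqref{eq:predict}, this gives $V\ge n^{1+\beta'-o(1)}/k$.

\smallskip
Finally, $\sigma_n^2$ is at least the mean of the conditional variance, and $k\le(3h)^{d-1}$. This proves (b) with $\kappa=\beta'/2$.
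\end{proof}

\section{Upper bound for central moments}\label{sec:mom}
A bar over a random variable means that its mean has been subtracted.

\begin{lemma}\label{lem:third}
If every vertex of $G$ has degree at least $r\ge1$, then
\[
\E|\bar T_n|^3\le C\bigl(\sigma_n+D+n^{1/(2r+2)}\bigr)^3 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal E_j$ be generated by the weights of the edges with an endpoint strictly to the left of layer $j$. From the endpoint of an optimal crossing to layer $j$, there are $r+1$ edge-disjoint paths of at most two edges to layer $j+1$. Their weights are independent of $\mathcal E_j$. Hence the increment $T_{j+1}-T_j$ is nonnegative, has mean at most $\mu$, and satisfies
\begin{equation}\label{eq:incr}
\pr(T_{j+1}-T_j>y)\le Cy^{-2r-2}.
\end{equation}

Put $s=\sigma_n+D\|\omega\|_2$. Lemma~\ref{lem:glue}, with one cut at $j$, gives first $\sigma_{n-j}\le s$ and then
\begin{equation}\label{eq:rest}
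\E[(\bar T_n-\bar T_j)^2\mid\mathcal E_j]\le9s^2 .
\end{equation}
Let $y\ge5s$, and let $\zeta$ be the first $j$ with $|\bar T_j|>2y$. This is a stopping time. By~\eqref{eq:rest}, given $\zeta\le n$, the event $|\bar T_n-\bar T_\zeta|>y$ has probability at most $9s^2/y^2\le1/2$. Therefore
\[
\pr(\zeta\le n)\le2\pr(|\bar T_n|>y)\le2s^2/y^2 .
\]
If $|\bar T_n|>4y$, then $\zeta\le n$, and either some increment exceeds $y$ or $|\bar T_n-\bar T_\zeta|>y$. Thus, by~\eqref{eq:incr},
\[
\pr(|\bar T_n|>4y)\le18s^4/y^4+Cny^{-2r-2}.
\]
With $s'=s+n^{1/(2r+2)}$, the right side is at most $C(s'/y)^4$ for $y\ge5s'$. Integrating against $y^2\,dy$ proves the lemma.
\end{proof}

\section{Proofs of the central limit theorems}\label{sec:clt}
We use the Berry--Esseen theorem in Wasserstein distance~\cite{gol}: for i.i.d.\ variables $X_1,\dots,X_j$ with variance $\sigma^2>0$,
\[
\cW(X_1+\dots+X_j)\le\frac{\E|\bar X_1|^3}{\sigma^3\sqrt j}.
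\]

\begin{proof}[Proof of Proposition~\ref{prop:clt}]
Put $\eps=(D+n^{1/(2r+2)})/\sigma_n$. Since $\cW\le2$, we may assume that $\eps$ is small. Let $j=\lceil\eps^{-2/3}\rceil$. Then $j\le n$, because $\sigma_n\le Cn$.

Cut the cylinder into $j$ blocks of length $l=\lfloor n/j\rfloor$ and a remainder of length less than $j$. Let $S$ be the sum of the passage times across the $j$ blocks, and let $V$ be any of $a_n,t_n,T_n$. The passage time across the remainder has $L^2$ norm at most $Cj$. So Lemma~\ref{lem:glue} gives
\[
\|\bar V-\bar S\|_2\le CjD\le C\eps^{1/3}\sigma_n .
\]
Taking $V=T_n$ shows that $\sqrt j\,\sigma_l=\|\bar S\|_2\ge\sigma_n/2$. This has two consequences. First, the standardized versions of $V$ and $S$ differ by at most $C\eps^{1/3}$ in $L^2$. Second, $\sigma_l\ge\eps\sigma_n$, so Lemma~\ref{lem:third} gives $\E|\bar T_l|^3\le C\sigma_l^3$. Hence $\cW(S)\le Cj^{-1/2}\le C\eps^{1/3}$, and the proposition follows.
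\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
Take $c_1=(4A)^{-2}$. Proposition~\ref{prop:var}(a) gives $\sigma_n^2\ge cn^{3/4}$. Also $\log D\le\sqrt{\log k\log D}\le\frac14\log n$. Apply Proposition~\ref{prop:clt} with $r=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $c_0=\min\{\kappa/12,\sqrt{c_1}\}$. For $G=[-h,h]^{d-1}$ we have $k=(2h+1)^{d-1}$ and $D=2h(d-1)$, and we may take $r=d-1$.

If $h\le n^{c_0/\sqrt d}$, then $\log k\log D\le c_1(\log n)^2$ for large $n$, and Theorem~\ref{thm:gen} applies.

Otherwise $h\le n^\alpha$ with $\alpha=(1+\kappa/2)/(d+1)$. Then
\[
1+\kappa-(d-1)\alpha=2\alpha+\kappa/2\le3/4,
\]
so Proposition~\ref{prop:var}(b) gives $\sigma_n\ge n^{\alpha+\kappa/4}$. Since $D+n^{1/(2d)}\le Cn^\alpha$, Proposition~\ref{prop:clt} gives the bound $Cn^{-\kappa/12}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:xi}]
The preceding proofs show that $h_n=o(\sigma_n)$. By Lemma~\ref{lem:glue}, $\var a_n(h_n)\sim\sigma_n^2$. Fix an integer $K$. For $1\le i\le K$, translate the cylinder and both endpoints by $3ih_ne_2$. Let $V_i$ be the passage time in the translated cylinder, and $V_i'$ the unrestricted passage time.

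The $V_i$ are independent, so $(V_i-V_j)/\sigma_n$ converges in law to $N(0,2)$ for $i\ne j$. On the other hand, the triangle inequality gives $\E|V_i'-V_j'|\le6Kh_n\mu=o(\sigma_n)$. Hence $\pr(V_i=V_i',\,V_j=V_j')\to0$. By Bonferroni's inequality, $K\pr(V_1=V_1')\le1+o(1)$. Since $K$ is arbitrary, the corollary follows.
\end{proof}

\end{document}
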